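\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\DL}{\mathrm{DL}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\bH}{\mathbf H}
\newcommand{\bv}{\mathbf v}
\newcommand{\bb}{\mathbf b}
\newcommand{\sM}{\mathsf M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fv}{\mathfrak v}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GU}{GU}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
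\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\numberwithin{equation}{subsection}

\begin{document}

\title{The reduced scheme underlying a Rapoport-Zink space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the reduced scheme underlying a Rapoport-Zink space of Hodge type, for any tamely ramified group, any parahoric level, and any isogeny class. It is a disjoint union of smooth affine varieties cut out by Artin-Schreier equations. This is a statement about the scheme itself, not about its perfection. At hyperspecial level we also obtain smooth fibrations over Deligne-Lusztig varieties. We deduce that the irreducible components of the supersingular space of type $\GU(r,s)$ are of general type when $p>r+s$.
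\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Rapoport-Zink space \cite{RZ} classifies $p$-divisible groups with extra structure in a fixed isogeny class. Its existence is known in great generality, but the existence proofs say little about what its underlying reduced scheme looks like.

The best understood examples are those modeled on the work of Vollaard-Wedhorn \cite{VW} on $\GU(1,n-1)$, in which the reduced scheme is a union of Deligne-Lusztig varieties. By G\"ortz-He-Nie \cite{GHN}, such a description can be expected only for a short list of data, the fully Hodge-Newton decomposable ones. In the Siegel case one also has the flag type quotients of Li-Oort \cite{LO}.

Beyond these cases, most of what is known holds only up to universal homeomorphism. It is now usually phrased in terms of affine Deligne-Lusztig varieties in the perfect flag varieties of Zhu \cite{Zhu} and Bhatt-Scholze \cite{BS}. This applies to the semi-module strata of de Jong-Oort \cite{dJO}, Viehmann \cite{Vie} and Hamacher-Viehmann \cite{HV}, to the reduction method of He \cite{He}, and to the irreducible components constructed by Xiao-Zhu \cite{XZ} and Nie \cite{Nie}. For instance, in the basic hyperspecial case Nie shows that each semi-module stratum is the perfection of \emph{some} smooth variety (see also \cite[\S 2.3]{Shi}). This does not identify the corresponding subscheme of the Rapoport-Zink space, or show that it is smooth.

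Fox-Howard-Imai \cite{FHI}, building on \cite{FI}, removed this ambiguity for $\GU(2,n-2)$. Using auxiliary moduli spaces of isogenies, they showed that each irreducible component has a dense open subscheme that fibers smoothly over a Deligne-Lusztig variety.

The purpose of this paper is to remove the ambiguity in general. We use no auxiliary moduli spaces. Instead we write down the universal Dieudonn\'e crystal on each stratum.

\subsection{Statement of the results}

Let $k=\overline{\mathbb F}_p$, $W=W(k)$ and $K=W[1/p]$. We start with a connected reductive group $G$ over $\Q_p$ that splits over a tamely ramified extension, an element $b\in G(K)$, and a finite family of lattices in a faithful representation of $G$. The lattices are assumed to define a smooth model $\cG$ of $G$ with parahoric identity component. Let $J_b$ be the twisted centralizer of $b$.

These data determine a reduced $k$-scheme $\RZ^\red$; see Definition \ref{def:RZ}. We allow all Hodge types at once, so the reduced schemes underlying the usual Rapoport-Zink spaces for these data are unions of Kottwitz-Rapoport strata of $\RZ^\red$. Our main result is proved as Theorem \ref{thm:paving}.

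\begin{bigtheorem}\label{A}
The scheme $\RZ^\red$ is a locally finite disjoint union of reduced locally closed subschemes, each contained in one Kottwitz-Rapoport stratum and isomorphic to
\begin{equation}\label{AS}
\Spec \frac{k[t_1^{\pm1},\dots,t_f^{\pm1},u_1,\dots,u_d,w_1,\dots,w_n]}{(w_j^{q_j}-w_j-P_j)_{1\le j\le n}} .
\end{equation}
Here $q_j>1$ is a power of $p$, and $P_j$ does not involve $w_j,\dots,w_n$. In particular each piece is finite \'etale over $\mathbb G_m^f\times\mathbb A^d$.

If $J_b$ is anisotropic modulo its center then $n=0$ for every piece, and so every irreducible component of $\RZ^\red$ is a rational variety.
\end{bigtheorem}

The pieces are indexed by folded galleries in an apartment, from which $f$ and $d$ can be read off. The $P_j$ are produced by a finite recursion. The decomposition of the set of points is adapted from the method used to compute dimensions of affine Deligne-Lusztig varieties in \cite{GHKR} and \cite{MST}, which goes back to Deodhar \cite{Deo}. What is new is the determination of the scheme structure.

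At hyperspecial level one can use larger pieces. A point $x$ in the building of $J_b$ determines a subgroup $\cP_x\subset G(K)$, which for basic $b$ is the parahoric subgroup attached to $x$. The next result is contained in Theorem \ref{thm:fibration}, where we also compute the tangent spaces.

\begin{bigtheorem}\label{B}
Assume that $\cG$ is reductive. Let $S$ be a nonempty intersection of $\RZ^\red$ with a $\cP_x$-orbit, with its reduced structure. There is a smooth surjective morphism $S\to\DL$ to a smooth projective Deligne-Lusztig variety. Zariski locally on $\DL$, it is a composition of torsors under smooth commutative unipotent group schemes.
\end{bigtheorem}

For $\GU(2,n-2)$, these $S$ include the open pieces of irreducible components studied in \cite{FHI}. Those pieces cover the Rapoport-Zink space without taking closures, and Fox-Howard-Imai ask whether this persists in the setting of \cite{XZ}. Theorem \ref{thm:cover} shows that it does for the basic Rapoport-Zink spaces of Hodge type occurring there.

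\begin{bigtheorem}\label{C}
Assume that $\cG$ is reductive, $b$ is basic, and $J_b$ is unramified. For an irreducible component $Z\subset\RZ^\red$, let $x_Z$ be the vertex fixed by its stabilizer in $J_b(\Q_p)$, and let $Z^\circ$ be the part of $Z$ in the $\cP_{x_Z}$-orbit of its generic point. The schemes $Z^\circ$ are smooth and cover $\RZ^\red$. A point of $\RZ^\red$ is singular if and only if it lies on more than one irreducible component.
\end{bigtheorem}

The last result, Theorem \ref{thm:general type}, concerns an invariant of the closed components that cannot be read from their perfections.

\begin{bigtheorem}\label{D}
Consider the supersingular Rapoport-Zink space of type $\GU(r,s)$, for an unramified quadratic extension of $\Q_p$ and hyperspecial level. If $p>r+s$, every irreducible component of its reduced scheme is of general type.
\end{bigtheorem}

In particular these components are not separably uniruled, and the torsors in Theorem \ref{B} cannot in general be replaced by affine space bundles. The conclusion of Theorem \ref{D} fails in signature $(2,n-2)$ whenever $p<n$.

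The idea behind Theorems \ref{A} and \ref{B} is simple. The points of a piece are the solutions of an equation of Lang type in a filtered subgroup of $G(K)$. We solve it one graded step at a time, not over the Witt vectors of a perfect ring, but over a $p$-adic lift of a smooth $k$-algebra with an arbitrary lift of Frobenius. No $p$-th roots are ever extracted. The result is a smooth variety $Y$ with a family of lattices $g\Lambda$. These lattices define a Dieudonn\'e crystal, hence a $p$-divisible group by de Jong's theorem \cite{dJ}. Its Kodaira-Spencer map is $g^{-1}dg$, which is triangular in the coordinates of $Y$. So $Y\to\RZ^\red$ is unramified, and this pins down the scheme structure.

We do not describe the closures of the pieces, or the nonreduced structure of the formal scheme.

\subsection{General notation}

The prime $p$ is arbitrary, and $\sigma$ is the Frobenius of $K$. The perfection of a $k$-scheme $Y$ is written $Y^\pf$. Buildings are reduced buildings. The root group of an affine root $a$ fixes the half-apartment $a\ge0$. Dieudonn\'e theory is contravariant. Deligne-Lusztig varieties are those of \cite[\S4.4]{VW}, and need not be connected.

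\section{The Rapoport-Zink space}

This section defines $\RZ^\red$ and collects what we need from Bruhat-Tits theory.

\subsection{Description of the closed points}

Let $G\subset\GL(N_0)$ be our representation, and let $\Lambda_j\subset N_0$ be our finitely many $\Z_p$-lattices. The hypothesis on them is that the schematic closure $\cG$ of $G$ in $\prod_j\GL(\Lambda_j)$ is smooth, with parahoric identity component. Set
\[
\cK=\cG(W),\qquad N=N_0\otimes K,\qquad F=b\sigma,\qquad \phi(g)=b\sigma(g)b^{-1}.
\]
A $W$-lattice $L\subset N$ is a \emph{Dieudonn\'e lattice} if $pL\subset FL\subset L$. We assume that such lattices exist.

Let $\RZ(N)$ be the Rapoport-Zink space of $p$-divisible groups, without extra structure, attached to $N$. It is convenient to label a point of $\RZ(N)$ not by its Dieudonn\'e module $D\subset N$, but by the preimage $L=VD$ of the Hodge filtration. Thus $L$ is a Dieudonn\'e lattice and $D=p^{-1}FL$. The map $L\mapsto p^{-1}FL$ is an automorphism of the Witt vector Grassmannian of $N$. Hence, by \cite[Proposition 3.11]{Zhu}, this labeling identifies the perfection of $\RZ(N)^\red$ with the closed subscheme of Dieudonn\'e lattices in that Grassmannian.

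A point $y=g\cK$ of the flag variety $G(K)/\cK$ determines lattices $L_j(y)=g(\Lambda_j\otimes W)$. The resulting map to a product of Grassmannians is proper and universally injective, so it is a closed immersion of perfect ind-schemes. Write $Fy=b\sigma(g)\cK$.

\begin{definition}\label{def:RZ}
Let $\RZ^\red\subset\prod_j\RZ(N)^\red$ be the reduced closed subscheme with
\[
\RZ^\red(k)=\{y\in G(K)/\cK:\text{every $L_j(y)$ is a Dieudonn\'e lattice}\}.
\]
Its \emph{Kottwitz-Rapoport strata} are obtained by fixing the relative position of $y$ and $Fy$.
\end{definition}

The spaces of EL and PEL type in \cite{RZ} (for connected $G$) and the spaces of Hodge type in \cite{Kim,HP} are closed formal subschemes of such products. Their points are characterized by the relative position of $y$ and $Fy$. Their reduced schemes are therefore unions of Kottwitz-Rapoport strata.

\subsection{Orbits}\label{ss:orbits}

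Let $M\subset G_K$ be the centralizer of the Newton cocharacter of $b$. Then $J_b$ is the $\Q_p$-form of $M$ with Frobenius $\phi$. Fix a maximal $K$-split torus of $J_b$ that is defined over $\Q_p$ and contains a maximal $\Q_p$-split torus. Let $\cA$ be its apartment in the building of $G(K)$.

The operator $F$ acts on $\cA$. There is a nonempty affine subspace $\cA_b\subset\cA$ on which it acts as translation by a vector $v$, and $M$ is the centralizer of $v$. The space $\cA_b$ maps onto an apartment of $J_b$, and it contains points lying on no wall of $M$. Up to the action of $J_b(\Q_p)$, every point of the building of $J_b$ comes from $\cA_b$.

Let $P=MU$ be the parabolic subgroup whose unipotent radical has the roots $\alpha$ with $\alpha(v)<0$. With this sign, $\phi^n(u)\to1$ for every $u\in U(K)$. For $x\in\cA_b$ define $\phi$-stable groups
\[
\cP_x=U(K)\,M(K)_{x,0},\qquad \cP_x^+=U(K)\,M(K)_{x,0+},
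\]
where the subscripts denote Moy-Prasad subgroups. Their quotient is $\sM(k)$, for a connected reductive group $\sM$ on which $\phi$ induces a Frobenius endomorphism. Let $W_x$ be the Weyl group of $\sM$.

Fix an Iwahori subgroup $I\subset\cK$. A point of $G(K)/I$ or $G(K)/\cK$ determines a facet of the building, and we call the point \emph{standard} if this facet lies in $\cA$. By the Iwasawa and Bruhat decompositions, each $\cP_x$-orbit contains a standard point, unique up to $W_x$. The orbits are locally closed, and a bounded set meets only finitely many of them. If $x$ lies on no wall of $M$, then $W_x$ is trivial and $\cP_x^+$ has the same orbits as $\cP_x$. Compare \cite[\S11]{GHKR}.

Denote by $\fg_y\subset\Lie(G_K)$ the parahoric Lie algebra of a point $y$ of either flag variety. For $y\in G(K)/\cK$, our hypothesis on $\cG$ implies that $\fg_y$ consists of the elements preserving every $L_j(y)$.

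\subsection{Filtered subgroups}\label{ss:filtration}

Fix $x\in\cA_b$ and put $x'=x-Cv$. Here $C>0$ is chosen so that no affine root of $U$ vanishes at $x'$. For $r\ge0$ set
\[
H_r=(U(K)\cap G(K)_{x',r})\cdot M(K)_{x,r}.
\]
The jumps of this filtration are discrete, and $\phi(H_r)\subset H_r$ by our choice of $U$. For a standard point $z$, let $H_{r,z}$ be its stabilizer in $H_r$. We have $H_{r,z}=H_r$ for large $r$.

The groups $H_r$ and $H_{r,z}$ are the $W$-points of smooth affine models of $P$, denoted by the same letters, with Lie algebras $\fh_r$ and $\fh_{r,z}=\fh_r\cap\fg_z$. For $r>0$, the $k$-vector space $\fv_r=\fh_r/\fh_{r+}$ is the sum of a toral part and one line for each affine root $a$ of $P$ with $a(x')=r$. The image $\fv_{r,z}$ of $\fh_{r,z}$ is the sum of the toral part and the lines with $a\ge0$ on the facet of $z$.

Let $A$ be a flat $p$-adically complete $W$-algebra and put $R=A/pA$. The following hold functorially in $A$.
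\begin{enumerate}
\item[(F1)] We have $[H_r(A),H_s(A)]\subset H_{r+s}(A)$.
\item[(F2)] For $r>0$ we have $H_r(A)/H_{r+}(A)=\fv_r\otimes R$, and $H_{r,z}(A)$ has image $\fv_{r,z}\otimes R$. Likewise $H_0(A)/H_{0+}(A)=\sM(R)$, and $H_{0,z}(A)$ has image $Q_z(R)$ for a parabolic subgroup $Q_z\subset\sM$.
\item[(F3)] For standard $z$ and $z'$, the group $H_{r,z}\cap H_{r,z'}$ surjects onto the intersection of the images of $H_{r,z}$ and $H_{r,z'}$ in $H_r/H_{r+}$.
\end{enumerate}
These are standard facts \cite{BT,Yu,KP}. If $G$ splits over $K$, they follow from the product decomposition into a torus and root groups and the Chevalley relations. This is the only case in which we use them for $r=0$. For $r>0$, the tame case follows by taking invariants under a Galois group of order prime to $p$.

In any one argument only finitely many standard points occur. We always take $C$ so large that $H_0$ contains their full stabilizers in $\cP_x$. Then $H_{0+}=H_0\cap\cP_x^+$ contains their stabilizers in $\cP_x^+$.

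\begin{lemma}\label{lem:groups}
\begin{enumerate}
\item If $g\in\cP_x$ and $g^{-1}\phi(g)\in H_0$, then $g\in H_0$.
\item Let $H$ be $H_0$ or $H_{0+}$, and write $H_z$ for the stabilizer of $z$ in $H$. For $r>0$ and standard $z,z'$ we have $H_r\cap H_zH_{z'}=H_{r,z}H_{r,z'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may assume $g\in U(K)$, since $M(K)_{x,0}\subset H_0$. By induction $g^{-1}\phi^n(g)\in H_0$ for all $n$, and $\phi^n(g)\in H_0$ for large $n$.

For (2), suppose $hh'\in H_r$ with $h\in H_{s,z}$, $h'\in H_{s,z'}$ and $s<r$. The images of $h$ and $h'$ in $H_s/H_{s+}$ are inverse to each other. By (F3) there is an $\eta\in H_{s,z}\cap H_{s,z'}$ with the same image as $h$. Replace $(h,h')$ by $(h\eta^{-1},\eta h')$ and repeat.
\end{proof}

\section{Families over Frobenius lifts}

We now give the two constructions on which everything rests. The first turns a family of lattices into a morphism to $\RZ(N)$ and computes its differential. The second produces the families.

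\subsection{From lattices to $p$-divisible groups}

Let $Y=\Spec(R)$ be smooth over $k$. A \emph{lift} of $Y$ is a flat $p$-adically complete $W$-algebra $A$ with $A/pA=R$, together with a $\sigma$-semilinear endomorphism lifting Frobenius. Lifts exist. If $Y'\to Y$ is smooth and affine, a lift $A$ of $Y$ extends to a lift $A'$ of $Y'$, with $A\to A'$ formally smooth and compatible with Frobenius.

Using the Frobenius of $A$, we extend $F$ to $N\otimes_WA$. We extend $\phi$ to $\GL(N\otimes_WA)$ and to $\End(N)\otimes_W\Omega$, where $\Omega$ is the module of continuous differentials of $A/W$. Frobenius carries $\Omega$ into $p\Omega$.

Each $s\in Y(k)$ lifts uniquely to a Frobenius-equivariant map $A\to W$. A subscript $s$ denotes specialization along this map. An element of $A[1/p]$ lies in $A$ if all its specializations lie in $W$. A \emph{lift} of a tangent vector $\xi\in T_sY$ is a continuous $W$-derivation $\partial:A\to W$ at $s$ that reduces to $\xi$. In expressions involving $\partial$ we omit the subscript $s$.

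\begin{proposition}\label{prop:crystal}
Let $\Lambda\subset N$ be a lattice and let $g\in\GL(N\otimes_WA)$. Set $L=g(\Lambda\otimes A)$ and $D=p^{-1}\phi(g)(F\Lambda\otimes A)$. Assume that
\begin{enumerate}
\item[(a)] $L_s$ is a Dieudonn\'e lattice for every $s\in Y(k)$;
\item[(b)] $\phi^n(dg\cdot g^{-1})\to0$ as $n\to\infty$.
\end{enumerate}
Then the trivial connection $d$ on $N\otimes_WA$ preserves $D$. There is a morphism $\pi:Y\to\RZ(N)^\red$ whose perfection classifies $L\otimes_AW(R^\pf)$. If $\partial$ lifts $\xi\in T_sY$, then
\[
d\pi(\xi)\in\Hom(L_s/pD_s,\,D_s/L_s)
\]
is induced by $\partial g\cdot g^{-1}$. In particular, $d\pi(\xi)=0$ if and only if $\partial g\cdot g^{-1}$ preserves $L_s$.
\end{proposition}

\begin{proof}
By (a), the inclusions $pD\subset L\subset D$ hold at every $s$, and hence hold over $A$. The $R$-module $D/L$ has projective dimension at most one over $A$. It is therefore projective over $R$, by the Auslander-Buchsbaum formula. So we may write
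\[
D=D'\oplus D'',\qquad L=D'\oplus pD''.
\]
Choosing connections on $D'$ and $D''$ gives a connection preserving both $D$ and $L$.

Put $\omega=dg\cdot g^{-1}$. The connection $d-\omega$ preserves $L$, and $d-\phi(\omega)$ preserves $D$. Comparing each with the connection just chosen gives
\[
\omega-\phi(\omega)\in E:=(\End D+\End L)\otimes_A\Omega .
\]
We have $\phi(\End L)\subset\End D$ and $\End D\subset p^{-1}\End L$. Since Frobenius carries $\Omega$ into $p\Omega$, it follows that
\[
\phi(E)\subset\End D\otimes\Omega\subset E .
\]
Thus $\omega-\phi^n(\omega)\in E$ for all $n$, and (b) gives $\omega\in E$. Hence $\phi(\omega)\in\End D\otimes\Omega$, and so $d$ preserves $D$.

As $F(L)$ generates $pD$, the submodule generated by $F(D)$ lies between $pD$ and $D$. The connection $d$ is topologically quasi-nilpotent and $F$ is horizontal. So $D$ is a Dieudonn\'e crystal on $Y$, isogenous to a constant one. Over a smooth $k$-scheme, the Dieudonn\'e functor is an anti-equivalence from $p$-divisible groups to Dieudonn\'e crystals \cite[Main Theorem 1]{dJ}. We obtain a $p$-divisible group with a quasi-isogeny, and this defines $\pi$. Base change to $W(R^\pf)$ identifies $\pi^\pf$.

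The Hodge filtration is $L/pD\subset D/pD$, since both are local direct summands and they agree at every $k$-point. By Grothendieck-Messing theory, $d\pi$ is the Kodaira-Spencer map $L/pD\to(D/L)\otimes\Omega$ induced by $d$. It sends $g\lambda$ to $(dg)\lambda$ for $\lambda\in\Lambda$.
\end{proof}

Hypothesis (b) holds for every $g\in H_0(A)$. Indeed $dg\cdot g^{-1}\in\fh_0\otimes\Omega$, and $\phi(\fh_0\otimes\Omega)\subset p\fh_0\otimes\Omega$.

As in \cite{FHI}, isomorphisms will be recognized by their differentials.

\begin{lemma}\label{lem:iso}
Let $\pi:Y\to S$ be a morphism of $k$-schemes of finite type, with $S$ reduced. If $\pi^\pf$ is an isomorphism and $\pi$ is injective on tangent spaces, then $\pi$ is an isomorphism.
\end{lemma}

\begin{proof}
The morphism $\pi$ is a universal homeomorphism, so it is finite and radicial. It is also unramified, and hence is a closed immersion. A surjective closed immersion into a reduced scheme is an isomorphism.
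\end{proof}

\subsection{A tower of torsors}\label{ss:tower}

Let $H$ be $H_0$ or $H_{0+}$. Suppose $z_0,\dots,z_m$ are standard points, with $m\ge1$ and $\phi(H_{z_m})=H_{z_0}$. Put $\bH=H^m$ and $\bH_r=H_r^m$, and define
\[
\Phi(g_1,\dots,g_m)=(\phi(g_m),g_1,\dots,g_{m-1}),\qquad
B=\prod_{i=1}^mH_{z_i},\qquad B'=\prod_{i=1}^mH_{z_{i-1}} .
\]
Thus $\Phi(B)=B'$. For $r>0$, let $\bb_r,\bb'_r\subset\bv_r=\fv_r^m$ be the graded pieces of $B$ and $B'$.

Suppose we are given a smooth affine $Y_0$ with a lift $A_0$, and elements $e\in\bH_{0+}(A_0)$ and $\gamma\in\bH(A_0)$. Assume that every $e_s$ normalizes $B$ and $B'$, and that
\[
\gamma^{-1}\Phi(\gamma)\in\bH_{0+}(A_0)\,B'(A_0).
\]
We wish to parametrize
\begin{equation}\label{Sigma}
\Sigma=\{(s,gB)\in Y_0(k)\times\bH/B:\ g\in\gamma_s\bH_{0+}B,\ \ g^{-1}\Phi(g)\in Be_sB'\}.
\end{equation}

For $r>0$, consider the endomorphism $\psi=\Ad(\gamma^{-1}\Phi(\gamma))\circ\Phi$ of the vector group $\bv_r$ over $Y_0$. It carries $\bb_r$ into $\bb'_r$. Its differential is nilpotent, because $\Phi$ shifts the factors and Frobenius has zero differential. Hence $1-\psi$ is \'etale and surjective. It therefore induces a smooth surjective homomorphism of $Y_0$-group schemes
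\begin{equation}\label{lang}
1-\psi:\ \bv_r/\bb_r\longrightarrow\bv_r/(\bb_r+\bb'_r).
\end{equation}
Its kernel $\mathscr U_r$ is smooth, commutative and unipotent. Let $r_1<\dots<r_n$ be the positive jumps $r$ with $\bH_r\not\subset B\cap B'$.

\begin{proposition}\label{prop:tower}
There is a tower of smooth affine schemes $Y=Y_n\to\dots\to Y_0$, a lift $A$ of $Y$ over $A_0$, and an element $g\in\gamma\bH_{0+}(A)$ with
\[
g^{-1}\Phi(g)\in eB'(A),
\]
having the following properties.
\begin{enumerate}
\item The scheme $Y_i$ is the preimage under \eqref{lang}, for $r=r_i$, of a section of the target over $Y_{i-1}$. In particular it is a $\mathscr U_{r_i}$-torsor over $Y_{i-1}$.
\item The element $g$ defines a closed immersion $Y^\pf\to Y_0^\pf\times\bH/B$, whose image has $\Sigma$ as its set of $k$-points.
\item If $\xi\ne0$ is a tangent vector to $Y$ with image zero in $Y_0$, then $g^{-1}\partial g\notin\Lie(B)$ for some lift $\partial$ of $\xi$.
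\end{enumerate}
\end{proposition}

\begin{proof}
Put $r=r_i$. Suppose we have constructed $Y_{i-1}$, a lift $A_{i-1}$, and $g\in\gamma\bH_{0+}(A_{i-1})$ with
\begin{equation}\label{induction}
g^{-1}\Phi(g)=c\,e\,h,\qquad c\in\bH_r(A_{i-1}),\quad h\in B'(A_{i-1}).
\end{equation}
For $i=1$ we take $g=\gamma$. If $u$ is a point of $\bH_r$, replacing $g$ by $gu$ replaces $c$ by
\[
c'=u^{-1}c\cdot(eh)\Phi(u)(eh)^{-1}.
\]
The image of $c'$ in $\bv_r$ is $\bar c-(1-\psi)\bar u$. Define $Y_i\subset(\bv_r/\bb_r)\times Y_{i-1}$ by the equation
\begin{equation}\label{step}
(1-\psi)\bar u\equiv\bar c\pmod{\bb_r+\bb_r'},
\end{equation}
and choose any lift $A_i$ of $Y_i$ over $A_{i-1}$.

Represent the tautological solution by a section $\bar u$ of $\bv_r$. After adding a section of $\bb_r$ to it, we may assume that $\bar c-(1-\psi)\bar u$ lies in $\bb'_r$. Lift $\bar u$ to $u_i\in\bH_r(A_i)$. By (F2), the corresponding $c'$ is congruent modulo $\bH_{r+}(A_i)$ to an $A_i$-point of $B'\cap\bH_r$. By (F1), this point commutes with $e$ modulo $\bH_{r+}(A_i)$. So $gu_i$ satisfies \eqref{induction} for the next jump. After $n$ steps, $e^{-1}ce$ lies in $B'(A_n)$. We take $A=A_n$ and $g=\gamma u_1\cdots u_n$, and (1) holds by construction.

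Now we prove (2). The fibration $\bH/\bH_{r+}B\to\bH/\bH_rB$ has fiber $(\bv_r/\bb_r)^\pf$, and $\gamma u_1\cdots u_{i-1}$ trivializes its pullback to $Y_{i-1}^\pf$. By induction on $i$, the map
\[
Y_i^\pf\to Y_0^\pf\times\bH/\bH_{r_i+}B
\]
is a closed immersion. The image of $Y(k)$ clearly lies in $\Sigma$.

Conversely, take a point of $\Sigma$, and suppose that modulo $\bH_r$ it comes from a $k$-point of $Y_{i-1}$. Specialize \eqref{induction} at that point, and write our coset as $guB$ with $u\in\bH_r$. The condition defining $\Sigma$ says that $c'\in BeB'e^{-1}=BB'$. By Lemma \ref{lem:groups}(2), the element $\bar u$ satisfies \eqref{step}. So modulo $\bH_{r+}$ our point comes from $Y_i$. This proves (2).

For (3), let $i$ be minimal such that $\xi$ has nonzero image in $Y_i$. As $A$ is formally smooth over $A_{i-1}$, we may choose a lift $\partial$ vanishing on $A_{i-1}$. Apply (F2) to $W[\epsilon]/(\epsilon^2)$. This shows that $g^{-1}\partial g$ lies in $\Lie(\bH_{r_i})$, with image $\xi(\bar u_i)$ in $\bv_{r_i}/\bb_{r_i}$. That image is nonzero by the choice of $i$.
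\end{proof}

\section{Decomposition by locally closed subsets}

In this section we prove Theorem \ref{A}. Fix $x\in\cA_b$ lying on no wall of $M$, and abbreviate $\cP=\cP_x^+$, $H=H_{0+}$ and $\fh=\Lie(H)$.

\subsection{Galleries}

Call an affine root \emph{positive} if its root group lies in $\cP$. Exactly one of $\pm a$ is positive.

Suppose $z,z^*\in G(K)/I$ are standard points whose relative position is a simple reflection. They lie on a projective line in $G(K)/I$. Let $a$ be the positive affine root vanishing on the wall between them, and label the points so that $a>0$ on the alcove of $z$. We call $z$ the \emph{near} point and $z^*$ the \emph{far} point of the line.

The stabilizer $\cP_z$ preserves the line. It acts on the complement of $z$ by translations, through a surjection $\cP_z\to k$ with kernel $\cP_{z^*}$. On graded pieces, $H_z$ and $H_{z^*}$ differ only by the line of $a$.

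We make two auxiliary choices once and for all.
\begin{itemize}
\item For each standard point of $G(K)/\cK$, choose a standard lift to $G(K)/I$ whose alcove is on the positive side of every wall containing the facet. The point and its lift have the same stabilizer in $\cP$, and their parahoric Lie algebras have the same intersection with $\fh$.
\item For each class in $I\backslash G(K)/\cK$, choose a representative $w$ of minimal length in the Iwahori-Weyl group, and a reduced expression $w=\mathsf s_1\cdots\mathsf s_l\tau$ with $\tau$ of length zero.
\end{itemize}

Let $y\in\RZ^\red(k)$, and let $z$ be the standard point of $\cP y$. Then $Fy\in\cP Fz$. If $z_0$ is the chosen lift of $Fz$, then $Fy$ has a unique lift $y_0\in\cP z_0$. Let $w$ represent the relative position of $y_0$ and $y$. There is a unique sequence
\[
y_0,y_1,\dots,y_l\in G(K)/I
\]
in which $(y_{i-1},y_i)$ has relative position $\mathsf s_i$ and $y_l\tau$ lifts $y$. Let $z_i$ be the standard point of $\cP y_i$. Finally put $m=l+1$, $y_m=y$ and $z_m=z$.

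\begin{definition}
The \emph{type} of $y$ is $\delta=(w;z_0,\dots,z_m)$. Let $S_\delta\subset\RZ^\red$ be the locus of points of type $\delta$, with its reduced structure.
\end{definition}

Each step of the construction is a morphism of perfect schemes on the locus where the preceding invariants are constant. So the $S_\delta$ are locally closed. They form a locally finite partition refining the Kottwitz-Rapoport stratification.

For $1\le i\le l$ there are three possibilities. We call $i$ an \emph{ascent} if $z_{i-1}$ is near and $z_i$ is far, a \emph{descent} if $z_{i-1}$ is far and $z_i$ is near, and a \emph{fold} if $z_{i-1}=z_i$. At a fold, $z_i$ is the far point of its line of type $\mathsf s_i$.

\subsection{Structure of the strata}

\begin{theorem}\label{thm:paving}
Suppose $S_\delta$ is nonempty, and $\delta$ has $f$ folds and $d$ ascents. Then $S_\delta$ is isomorphic to a scheme of the form \eqref{AS}. If $J_b$ is anisotropic modulo its center, then $S_\delta\cong\mathbb G_m^f\times\mathbb A^d$.
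\end{theorem}

\begin{proof}
Let $Y_0=\mathbb G_m^f$, with one coordinate $t_i$ for each fold, and choose a lift $A_0$. At a fold $i$, let $z_i^\flat$ be the near point of the line, and let $a$ be the positive affine root of the wall. Choose an $A_0$-point $e_i$ of $H_{a(x'),z_i^\flat}$ lifting $t_i$ times a basis vector of the line of $a$. Its specializations normalize $H_{z_i}$ and represent each nontrivial coset of $H_{z_i^\flat}/H_{z_i}$ exactly once. For all other $i\le m$ set $e_i=1$.

Apply Proposition \ref{prop:tower} with $e=(e_i)$ and $\gamma=1$. We obtain $Y$, $A$ and $g=(g_1,\dots,g_m)$. Setting $g_0=\phi(g_m)$, we have
\begin{equation}\label{edges}
g_i^{-1}g_{i-1}\in e_iH_{z_{i-1}}(A)\qquad(1\le i\le m).
\end{equation}

\begin{lemma}\label{lem:perfect}
The map $s\mapsto g_{m,s}z$ defines an isomorphism $Y^\pf\cong S_\delta^\pf$.
\end{lemma}

\begin{proof}
For $s\in Y(k)$ put $y_i=g_{i,s}z_i$. Then $y_0$ lifts $Fy_m$. By \eqref{edges}, the pair $(y_{i-1},y_i)$ is $\cP$-conjugate to $(e_{i,s}z_{i-1},z_i)$. Hence $y_m$ has type $\delta$.

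Conversely, let $y$ have type $\delta$. By the description of the action on a line, there is a unique $t\in Y_0(k)$ for which we can write
\[
(y_{i-1},y_i)=h_i(e_{i,t}z_{i-1},z_i),\qquad h_i\in\cP .
\]
With $h_0=\phi(h_m)$ we have $h_i^{-1}h_{i-1}\in e_{i,t}\cP_{z_{i-1}}\subset H$. So $h_m^{-1}\phi(h_m)\in H$. By Lemma \ref{lem:groups}(1), $h_m$ lies in $H$, and then so does every $h_i$. Thus $(t,(y_1,\dots,y_m))$ is a point of \eqref{Sigma}.

These two constructions are inverse to each other, and both are morphisms of perfect schemes. The lemma follows from Proposition \ref{prop:tower}(2).
\end{proof}

Apply Proposition \ref{prop:crystal} to $g_m$ and each lattice $L_j(z)$. Since $Y$ is reduced, we obtain a morphism $\pi:Y\to S_\delta$ whose perfection is the isomorphism of Lemma \ref{lem:perfect}.

\begin{lemma}\label{lem:unramified}
The morphism $\pi$ is injective on tangent spaces.
\end{lemma}

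\begin{proof}
Suppose $\xi\in T_sY$ satisfies $d\pi(\xi)=0$, and let $\partial$ be any lift of $\xi$. Put $y_i=g_{i,s}z_i$, $\fg_i=\fg_{y_i}$ and $\omega_i=\partial g_i\cdot g_i^{-1}\in\fh$. We claim that
\begin{equation}\label{rigid}
\omega_i\in\fg_i\qquad(0\le i\le m).
\end{equation}

For $i=m$ this follows from the last assertion of Proposition \ref{prop:crystal}. The first assertion of that proposition shows that $\omega_0$ preserves every $L_j(Fy_m)$. By the choice of $z_0$, this gives $\omega_0\in\fg_0$.

For $1\le i\le l$, the element $g_i^{-1}g_{i-1}$ is an $A$-point of the stabilizer of the near point of the line in question. The parahoric Lie algebra of the panel between $y_{i-1}$ and $y_i$ is $\fg_{i-1}+\fg_i$. Differentiating therefore gives
\begin{equation}\label{difference}
\omega_{i-1}-\omega_i\in\fg_{i-1}+\fg_i .
\end{equation}
Similarly $\omega_l-\omega_m\in\fg_l\subset\fg_m$, so $\omega_l\in\fg_m$.

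The minimal gallery $y_0,\dots,y_l$ lies in some apartment. Decompose $\Lie(G_K)$, and with it each $\fg_i$ and $\omega_i$, into weight spaces for the split torus of that apartment. A minimal gallery crosses each wall at most once. So for each weight $\alpha$, the sequence of lattices $\fg_{0,\alpha},\dots,\fg_{l,\alpha}$ is monotone.

If the sequence is increasing, \eqref{difference} gives $\omega_{i,\alpha}\in\fg_{i,\alpha}$ by induction from $i=0$. If it is decreasing, \eqref{difference} gives $\omega_{l,\alpha}\in\fg_{0,\alpha}\cap\fg_{m,\alpha}$. By the minimality of $w$, no wall containing the facet of $y_m$ separates $y_0$ from $y_l$. Hence $\fg_0\cap\fg_m\subset\fg_l$, and we conclude by descending induction from $i=l$. This proves \eqref{rigid}.

Equivalently, $g_i^{-1}\partial g_i\in\Lie(H_{z_i})$ for all $i$. At a fold, $z_{i-1}=z_i$ and $e_{i,s}$ normalizes $H_{z_i}$. Differentiating \eqref{edges} there gives $e_i^{-1}\partial e_i\in\Lie(H_{z_i})$, which means that $\xi(t_i)=0$. So $\xi$ has image zero in $Y_0$, and $g^{-1}\partial g\in\Lie(B)$ for every lift $\partial$. By Proposition \ref{prop:tower}(3), $\xi=0$.
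\end{proof}

By Lemma \ref{lem:iso}, $\pi$ is an isomorphism. It remains to write out the equations \eqref{step}.

The space $\bv_r/\bb_r$ has one coordinate $u_{a,i}$ for each $1\le i\le m$ and each positive affine root $a$ that has $a(x')=r$ and is negative on the facet of $z_i$. There is one equation for each such pair for which $a$ is also negative on $z_{i-1}$. It reads
\[
u_{a,i}-u_{a,i-1}=c_{a,i}\quad(i>1),\qquad u_{a,1}-\varepsilon_a u_{\phi^{-1}(a),m}^{\,p}=c_{a,1},
\]
where the $c_{a,i}$ are functions on the previous stage of the tower. Here $\varepsilon_a\in k^\times$ if $a$ is a root of $M$. If $a$ is a root of $U$ the term involving $\varepsilon_a$ is absent, because $\phi$ raises the depth of such roots.

Each variable is the first term of at most one equation and the second term of at most one. So the system splits into chains and cycles. In a chain we eliminate every variable except possibly the initial one. A variable $u_{a,i}$ remains free exactly when $a$ is nonnegative on $z_{i-1}$, and there is one such pair $(a,i)$ for each ascent. A cycle reduces to a single equation $u-\varepsilon u^q=c$ with $\varepsilon\in k^\times$. After rescaling $u$, this becomes $w^q-w=P$. We have obtained \eqref{AS}.

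A cycle comes from a $\phi$-orbit of affine roots of $M$, all positive at $x$ and all negative on the facet of $z$. If $J_b$ is anisotropic modulo its center, the gradients of these roots sum to zero. The sum of the orbit is then a constant that is both positive and negative. So in this case there are no cycles.
\end{proof}

The generic point of an irreducible component $Z\subset\RZ^\red$ lies in some $S_\delta$, and the connected component of $S_\delta$ containing it is open and dense in $Z$. This completes the proof of Theorem \ref{A}.

\section{Fibrations over Deligne-Lusztig varieties}

From now on $\cG$ is reductive. Then $G$ splits over $K$, and a point of $G(K)/\cK$ determines a special vertex, which we denote by the same letter. In this section $x\in\cA_b$ is arbitrary, $H=H_0$ and $\fh=\fh_0$. We fix a nonempty intersection $S$ of $\RZ^\red$ with a $\cP_x$-orbit, with its reduced structure.

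\subsection{A Deligne-Lusztig variety}

\begin{lemma}\label{lem:pair}
There is a standard point $z$ such that $(y,Fy)$ is $\cP_x$-conjugate to $(z,Fz)$ for every $y\in S(k)$. The points $z$ and $Fz$ are vertices of a common alcove.
\end{lemma}

\begin{proof}
A general point of $\cA_b$ determines a closed chamber $\mathcal C\subset\cA$ for the reflection group $W_x$, and $F(\mathcal C)=\mathcal C$. Each $\cP_x$-orbit contains exactly one standard point lying in $\mathcal C$.

Let $y\in S(k)$. The relative position of $y$ and $Fy$ is a cocharacter with weights $0$ and $1$ on a faithful representation, so it is minuscule. Hence $y$ and $Fy$ are vertices of a common alcove. Some element of $\cP_x$ moves this alcove into $\mathcal C$, and takes $(y,Fy)$ to a pair $(z,z')$. The point $z$ depends only on $S$. Both $z'$ and $Fz$ lie in $\mathcal C$ and in the orbit of $Fy$, so $z'=Fz$.
\end{proof}

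Write $z'=Fz$, $Q=Q_z$ and $Q'=Q_{z'}=\phi(Q)$. By the lemma, $Q\cap Q'$ is a parabolic subgroup of $\sM$. Define
\[
\DL=\{gQ\in\sM/Q:\ g^{-1}\phi(g)\in QQ'\}.
\]
This is the transverse intersection of $\sM/(Q\cap Q')\subset\sM/Q\times\sM/Q'$ with the graph of Frobenius. It is therefore smooth and projective, of dimension $\dim Q'/(Q\cap Q')$.

\subsection{Analysis of the fibration}

\begin{theorem}\label{thm:fibration}
Sending $gz$, for $g\in\cP_x$, to the class of $g$ in $\sM/Q$ defines a smooth surjective morphism $S\to\DL$. Zariski locally on $\DL$, it is a composition of torsors under the group schemes $\mathscr U_r$ of \S\ref{ss:tower}.

For a suitable $g\in\cP_x$ with $(y,Fy)=g(z,z')$, the Kodaira-Spencer map identifies
\begin{equation}\label{tangent}
T_yS\cong\fh_{0,z'}/(\fh_{0,z'}\cap\fh_{0,z})\subset\fg_{z'}/(\fg_{z'}\cap\fg_z).
\end{equation}
This space has a basis indexed by the affine roots $a$ of $\cP_x$ with $a(z')=0$ and $a(z)=-1$.
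\end{theorem}

\begin{proof}
By Lemmas \ref{lem:pair} and \ref{lem:groups}(1),
\[
S(k)=\{gH_z\in H/H_z:\ g^{-1}\phi(g)\in H_zH_{z'}\}.
\]
The map $\sM\to\sM/(Q\cap Q')$ has Zariski local sections. So $\DL$ is covered by affine opens $Y_0$ whose tautological point is represented by some $\bar\gamma\in\sM(Y_0)$ with $\bar\gamma^{-1}\phi(\bar\gamma)\in Q'(Y_0)$. Choose a lift $A_0$, and lift $\bar\gamma$ to $\gamma\in H(A_0)$.

By (F2) we may apply Proposition \ref{prop:tower} with $m=1$, $(z_0,z_1)=(z',z)$ and $e=1$. We obtain a tower $Y\to Y_0$ and an element $g\in H(A)$. Together they identify $Y^\pf$ with the perfection of the open subscheme $S_0\subset S$ whose points lie over $Y_0$. By Proposition \ref{prop:crystal}, this identification comes from a morphism $\pi:Y\to S_0$.

Suppose $d\pi(\xi)=0$. Then $g^{-1}\partial g\in\fh_{0,z}$ for every lift $\partial$ of $\xi$. Projecting to $\Lie(\sM)/\Lie(Q)$ shows that $\xi$ has image zero in $Y_0$. So $\xi=0$ by Proposition \ref{prop:tower}(3), and $\pi$ is an isomorphism by Lemma \ref{lem:iso}. The resulting morphisms $S_0\to Y_0$ glue, because they agree on $k$-points and $S$ is reduced.

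Finally, $g^{-1}\phi(g)\in H_{z'}(A)$, so the Dieudonn\'e crystals of Proposition \ref{prop:crystal} are $p^{-1}g(L_j(z')\otimes A)$. They are preserved by $d$, so $g^{-1}\partial g\in\fh_{0,z'}$ for every $\partial$. Thus $T_yS$ injects into the middle term of \eqref{tangent}. Both spaces have dimension
\[
\dim Q'/(Q\cap Q')+\sum_{r>0}\dim\,(\bb_r+\bb_r')/\bb_r,
\]
so they are equal.
\end{proof}

\section{Irreducible components}

We end with the proofs of Theorems \ref{C} and \ref{D}. Throughout, $\cG$ is reductive and $b$ is basic. The building $\mathcal B$ of $J_b$ is then the fixed locus of $F$ in the building of $G(K)$, and $\cP_x=G(K)_{x,0}$. For $x\in\mathcal B$ we refer to the schemes $S$ of Theorem \ref{thm:fibration} as \emph{$x$-strata}.

\subsection{Covering by smooth pieces}

Assume that $J_b$ is unramified, so that $\mathcal B$ contains hyperspecial vertices. We work on the open and closed part of $\RZ^\red$ where $(y,Fy)$ has a fixed relative position $\mu$. Let $\rho$ be half the sum of the positive roots.

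\begin{lemma}\label{lem:half}
If $x\in\mathcal B$ is hyperspecial, every $x$-stratum has pure dimension $\langle\rho,\mu\rangle$.
\end{lemma}

\begin{proof}
We may assume $x\in\cA_b$. There are $\langle2\rho,\mu\rangle$ affine roots $a$ with $a(z')=0$ and $a(z)=-1$. The map $a\mapsto-1-a$ matches them with the affine roots that vanish at $z$ and equal $-1$ at $z'$. Since $a(x)\in\Z$, exactly one of $a$ and $-1-a$ is nonnegative at $x$.

So the colengths of $\fh_{0,z}\cap\fh_{0,z'}$ in $\fh_{0,z'}$ and in $\fh_{0,z}$ add up to $\langle2\rho,\mu\rangle$. They are equal, because $\phi$ is an automorphism of $\fh_0$ taking $\fh_{0,z}$ to $\fh_{0,z'}$. Now use \eqref{tangent}.
\end{proof}

It follows that our scheme is equidimensional, and that each connected component of an $x$-stratum is open and dense in an irreducible component.

We use one further result: the stabilizer in $J_b(\Q_p)$ of an irreducible component $Z$ is a hyperspecial subgroup. This is due to Xiao-Zhu \cite{XZ} under mild hypotheses, and to He-Zhou-Zhu \cite{HZZ} in general; see also \cite{Nie}. The stabilizer has a unique fixed point $x_Z\in\mathcal B$. Let $Z^\circ$ be the intersection of $Z$ with the $x_Z$-stratum containing its generic point. It is a connected component of that stratum, and so is smooth.

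\begin{theorem}\label{thm:cover}
We have $\RZ^\red=\bigcup_ZZ^\circ$. A point of $\RZ^\red$ is smooth if and only if it lies on exactly one irreducible component.
\end{theorem}

\begin{proof}
Suppose $y$ lies on only one irreducible component. For any hyperspecial $x$, the $x$-stratum through $y$ contains an open neighborhood of $y$, so $y$ is a smooth point. The converse is clear.

For an irreducible component $Z$, define a function on $\mathcal B$ by
\[
R_Z(x)=\sup_{y\in Z(k)}\operatorname{dist}(x,y).
\]
The building is CAT(0) and $Z$ is bounded, so $R_Z$ has a unique minimum on the closed convex set $\mathcal B$. This minimum is fixed by the stabilizer of $Z$, and so it is attained at $x_Z$. If $x$ is hyperspecial, the closure relations among Schubert cells show that $R_Z(x)$ is the value of $\operatorname{dist}(x,\cdot)$ on the $x$-stratum containing the generic point of $Z$.

Now let $y$ be any $k$-point, and choose a hyperspecial $x\in\mathcal B$ as close to $y$ as possible. Let $Z$ be the closure of the connected component through $y$ of its $x$-stratum. Then
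\[
R_Z(x)=\operatorname{dist}(x,y)\le\operatorname{dist}(x_Z,y)\le R_Z(x_Z).
\]
Hence $x=x_Z$ and $y\in Z^\circ$.
\end{proof}

\subsection{The unitary case}

Let $\RZ$ be the special fiber of the supersingular Rapoport-Zink space of type $\GU(r,s)$, for the unramified quadratic extension of $\Q_p$ and principal polarizations. Put $n=r+s$. The Hodge bundle splits as $\omega=\omega_0\oplus\omega_1$, with summands of ranks $r$ and $s$. The cotangent bundle of $\RZ$ is $\omega_0\otimes\omega_1$.

We say that a projective variety is \emph{of general type} if, for some $m>0$, the rational $m$-canonical forms that are regular along every prime divisor of every normal model define a generically finite rational map. This implies that any smooth projective model has big canonical bundle, but does not presuppose that one exists.

A point is trivially of general type, so fix an irreducible component $Z\subset\RZ^\red$ of positive dimension.

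\begin{lemma}\label{lem:diagram}
After possibly exchanging $\omega_0$ with $\omega_1$ and $r$ with $s$, there are a smooth dense open $S\subset Z$ and a Young diagram $\lambda\subset\{1,\dots,r\}\times\{1,\dots,s\}$ with the following properties.
\begin{enumerate}
\item At each $y\in S(k)$ there are bases $(\epsilon_i)$ of $\omega_0^\vee$ and $(\epsilon_j')$ of $\omega_1^\vee$ such that $T_yS$ is spanned by the $\epsilon_i\otimes\epsilon_j'$ with $(i,j)\in\lambda$.
\item The first row of $\lambda$ is full and its last row is empty.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $J_b$ is the unitary similitude group of a hermitian space of dimension $n$. That space has a lattice of colength at most one in its dual. Let $x\in\mathcal B$ be the corresponding point, which we may take in $\cA_b$. In the building of $\GL_n(K)$, it is a vertex or the midpoint of an edge between two lattices of colength one. Let $S$ be the connected component of an $x$-stratum that is dense in $Z$, and let $z,z'$ be as in Theorem \ref{thm:fibration}.

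Identify the vector space underlying $\cA$ with $\mathbb R^n/\mathbb R(1,\dots,1)$. We can represent $z-x$ by a vector $u$ whose coordinates are integers, except for at most one in $\frac12+\Z$. Then $z'-x$ is represented by $u'=u+1_T$, for a subset $T\subset\{1,\dots,n\}$ with $\{|T|,|T^c|\}=\{r,s\}$. By \eqref{tangent}, the tangent space is spanned by the matrix units indexed by
\[
\lambda=\{(i,j)\in T\times T^c:\ u_i+1\le u_j\}.
\]
This is a Young diagram when $T$ is ordered by increasing $u_i$ and $T^c$ by decreasing $u_j$.

Let $a_-,a_+$ be the minimum and maximum of $u$ on $T$, and let $b_-,b_+$ be those on $T^c$. The map $F$ fixes $x$, takes $z$ to $z'$, and permutes the roots. So $\max u-\min u=\max u'-\min u'$, and we may set
\[
\theta=\min u'-\min u=\max u'-\max u\in[0,1].
\]
If $\theta=1$, then $b_-\ge a_-+1$ and $b_+\le a_+$. The first row is full and the last row is empty. If $\theta=0$, then $b_+\ge a_++1$ and $b_-\le a_-$. The first column is full and the last column is empty, and we transpose.

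In the remaining case $b_--a_-=\theta$ and $b_+-a_+=1-\theta$, so both differences equal $\frac12$. Only one coordinate of $u$ is nonintegral. Hence $a_-=a_+$ and $b_-=b_+=a_-+\frac12$. Then $\lambda$ is empty, contrary to $\dim Z>0$.
\end{proof}

The next lemma is an elementary form of the principle that the Hodge bundle in characteristic $p$ fails to be nef only by an amount of order $1/p$. Alexandre \cite{Ale} used this principle to show that smooth subvarieties of small codimension in Siegel varieties are of log general type.

\begin{lemma}\label{lem:slopes}
Assume $p>2$, and let $C\to\RZ^\red$ be a morphism from a smooth projective connected curve. On $C$, the bundles $\omega_0$ and $\omega_1$ have the same degree $h$. Every subbundle of $\omega_0^\vee$ or $\omega_1^\vee$ has degree at most $h/(p-2)$.
\end{lemma}

\begin{proof}
For $i\in\Z/2\Z$, the Hodge and conjugate filtrations on the $i$-th summand of the de Rham bundle give exact sequences
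\[
0\to\omega_i\to\mathscr D_i\to\omega_{i+1}^\vee\to0,\qquad
0\to(\omega_i^\vee)^{(p)}\to\mathscr D_i\to\omega_{i+1}^{(p)}\to0 .
\]
Comparing degrees gives $(p+1)(\deg\omega_0-\deg\omega_1)=0$.

Let $\nu\ge0$ be the largest degree of a subbundle, possibly zero, of $\omega_0^\vee$ or $\omega_1^\vee$. By duality, every subbundle of $\omega_i$ has degree at most $h+\nu$. By the first sequence, every subbundle of $\mathscr D_i$ has degree at most $h+2\nu$. By the second, some $\mathscr D_i$ has a subbundle of degree $p\nu$. Hence $(p-2)\nu\le h$.
\end{proof}

\begin{theorem}\label{thm:general type}
If $p>n$ then $Z$ is of general type.
\end{theorem}

\begin{proof}
Let $d=\dim Z$, and take $S$ and $\lambda$ as in Lemma \ref{lem:diagram}. The quotient $\omega_0\otimes\omega_1\to\Omega_S$ embeds $S$ in the Grassmann bundle over $Z$ of rank $d$ quotients of $\omega_0\otimes\omega_1$. Let $Z'$ be the closure of $S$ there, and let $\mathscr N$ be the tautological quotient on $Z'$. We first show that $\det\mathscr N$ is big.

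The subspace defined by $\lambda$ is stable under a Borel subgroup of $\GL_r\times\GL_s$, so its orbit in the Grassmannian is closed. Thus every fiber of $\mathscr N^\vee$ lies in this orbit. Any irreducible closed curve in $Z'$ is therefore dominated by a smooth projective curve $C$ carrying complete flags $\mathscr E_\bullet\subset\omega_0^\vee$ and $\mathscr E'_\bullet\subset\omega_1^\vee$ with
\[
\mathscr N^\vee=\sum_{(i,j)\in\lambda}\mathscr E_i\otimes\mathscr E'_j .
\]
Write $\lambda_i$ and $\lambda_j'$ for the lengths of the rows and columns of $\lambda$. Then
\[
\deg\mathscr N=-\sum_{j=1}^s\deg\mathscr E_{\lambda'_j}-\sum_{i=1}^r\deg\mathscr E'_{\lambda_i}.
\]
The full row contributes $h$ and the empty row contributes $0$. Applying Lemma \ref{lem:slopes} to the other $n-2$ terms gives
\[
\deg\mathscr N\ge h-\frac{n-2}{p-2}\,h=\frac{p-n}{2(p-2)}\deg\omega .
\]
So the $\Q$-divisor class $\det\mathscr N-\frac{p-n}{2(p-2)}\det\omega$ is nef on $Z'$.

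The line bundle $\det\omega$ is ample on $Z$. Indeed, by uniformization \cite[Theorem 6.30]{RZ}, $Z$ admits a finite morphism to a moduli space of polarized abelian varieties, and the Hodge line bundle is ample there \cite[Chapter V]{FC}. Hence $\det\omega$ is big on $Z'$. As $p>n$, it follows that $\det\mathscr N$ is big.

Over $S$, a section of $(\det\mathscr N)^{\otimes m}$ is an $m$-canonical form. It remains to see that these forms are regular on other models. Let $\mathcal O$ be the local ring of a prime divisor on a normal model of $Z$. By properness there is a map $\Spec(\mathcal O)\to Z'$, and composing with $Z'\to\RZ$ gives
\[
(\omega_0\otimes\omega_1)_{\mathcal O}\to\Omega_{\mathcal O/k}.
\]
This map factors through $\mathscr N$ at the generic point. Its target is free, so it factors through $\mathscr N$ over $\mathcal O$. Taking top exterior powers shows that every global section of $(\det\mathscr N)^{\otimes m}$ on $Z'$ is regular along the divisor.
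\end{proof}

\begin{remark}
The bound on $p$ cannot be improved uniformly in the signature, except possibly to $p\ge n$. In signature $(2,n-2)$ with $n\ge3$, one family of irreducible components consists of Fermat hypersurfaces of degree $p+1$ in $\mathbb P^{n-1}$, by \cite[Theorem A]{FHI} with $k=1$. These are of general type only when $p\ge n$.
\end{remark}

\end{document}
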